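\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\D}{\mathbf D}
\newcommand{\ii}{\mathrm i}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

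\begin{document}
\title{Membership in Groups of $3\times3$ Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the following question: can an algorithm tell whether a given matrix lies in the group generated by finitely many others? Mihailova showed that the answer is negative for $4\times4$ integer matrices. Her argument uses a direct product of two free groups, which is not available in dimension three.

We prove that the answer is already negative for $3\times3$ matrices over the Gaussian integers and over the Eisenstein integers. Over these rings, the subgroup membership problem for $\SL_n$ is therefore decidable exactly when $n\leq2$. The examples lie in lattices of $\SU(2,1)$. They come from a general theorem that replaces an embedding of $F_2\times F_2$ by a surjection onto it, in which one factor is made to dominate the other. The case of $\SL_3(\Z)$ remains open.
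\end{abstract}

\maketitle

\section{Introduction}

\subsection{Preliminary observations}

Throughout, $F$ is the free group on $a$ and $b$, $|u|$ is the length of $u\in F$, and
\[
\D=\{(u,u):u\in F\}\subset F\times F
\]
is the diagonal subgroup.

In their work on freeness in tensor products, Collins and Gaudreau Lamarre \cite[Propositions 1.5 and 1.6]{CGL} show that a diagonal family in a direct product of groups is governed by two mechanisms.
\begin{enumerate}[(A)]
\item When one factor dominates, the family behaves as it does in that factor, and the other factor is harmless.
\item The kernels of the two projections commute. When neither factor dominates, this forces relations.
\end{enumerate}

The much older theorem of Mihailova \cite{Mih} can be read as an application of (B). If elements $(e,r)$ are adjoined to $\D$, then conjugation by $\D$ produces every $(e,uru^{-1})$. Membership in the resulting subgroup encodes the word problem of a finitely presented group. Since $F\times F$ embeds in $\SL_4(\Z)$, membership is undecidable for $4\times4$ integer matrices.

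In dimension three there is no room for such commuting subgroups (Proposition \ref{prop:noproduct}). We consider instead groups that map \emph{onto} $F\times F$. The commutation in (B) then holds only up to errors in the kernel, and the kernel need not be finitely generated. Our main point, which loosely resembles (A), is that these errors can be absorbed: if the first factor moves slowly enough compared with the second, then the preimage of $\D$ is finitely generated.

\subsection{Main Problem}

A finitely generated subgroup $H$ of a matrix group $G$ has {\bf undecidable membership} if no algorithm determines whether a given element of $G$ lies in $H$. In a finitely generated abstract group, the element is given as a word in the generators. The {\bf membership problem} for $G$ is the version in which generators of $H$ are also part of the input.

\begin{problem}\label{prob:main}
Let $\OO$ be the ring of integers of a number field. Is the membership problem for $\SL_3(\OO)$ decidable?
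\end{problem}

Dimension three is the case left between Mihailova's theorem and the positive results for $\SL_2(\Z)$ and for $3$-manifold groups \cite{FW}. The question is most often posed for $\OO=\Z$; see the surveys \cite{Dong,Loh}. We answer it for the Gaussian and Eisenstein integers. Write $\zeta_d=\exp(2\pi\ii/d)$.

\begin{theorem}\label{thm:main}
Let $\OO=\Z[\ii]$ or $\OO=\Z[\zeta_3]$. Then $\SL_3(\OO)$ contains a finitely generated subgroup with undecidable membership. The membership problem for $\SL_n(\OO)$ is decidable if and only if $n\leq2$.
\end{theorem}

We know of no earlier undecidability result for subgroup membership in $\SL_3$ over an imaginary quadratic ring, or in a lattice of $\SU(2,1)$. The closest work is as follows.

Rips \cite{Rips} constructed hyperbolic groups with undecidable membership problem, but his construction gives no control of the dimension of a linear representation. Carvalho \cite{Car} recently proved that the Post correspondence problem for free groups is undecidable, with consequences for integer matrices of size four and five. Kazachkov \cite{Kaz} found subgroups with undecidable membership in the right-angled Artin groups of all cycles of length at least five, and Wang \cite{Wang} states that the pentagon group embeds in $\SL_3(\R)$. We use neither of the last two results. They cannot give Theorem \ref{thm:main}, because those Artin groups contain $F\times\Z$, which Proposition \ref{prop:noproduct} excludes.

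\subsection{Dominating Factors}

The form of domination that we need is metric, whereas the one in \cite{CGL} is algebraic.

\begin{definition}\label{def:dom}
Let $N$ be a normal subgroup of a group $\Gamma$, with a finite generating set $S=S^{-1}$, and let $\sigma:F\to\Gamma$ be a homomorphism. Let $V$ be a finite set, and suppose that $\Gamma$ acts on the right on $X=V\times F$ in such a way that
\[
(v,q)\,\sigma(u)=(v,qu).
\]
The {\bf height} of $x=(v,q)$ is $|x|=|q|$. We say that $\sigma$ {\bf dominates} $N$ if, for every $s\in S$ and every $u\in F$ with $|u|=2$, there is an expression
\begin{equation}\label{eq:word}
\sigma(u)\,s\,\sigma(u)^{-1}=s_1\cdots s_k,\qquad s_1,\dots,s_k\in S,
\end{equation}
such that $|xs_1\cdots s_j|\leq|x|+1$ for all $x\in X$ and all $j\leq k$.
\end{definition}

\begin{proposition}\label{prop:dom}
Suppose that $\Gamma$ is finitely generated, that $N$ is transitive on $X$, and that $\sigma$ dominates $N$. Then the stabilizer in $\Gamma$ of every point of $X$ is finitely generated.
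\end{proposition}

Domination can be arranged under mild hypotheses. Recall that a group is {\bf large} if a subgroup of finite index maps onto $F$.

\begin{definition}\label{def:bif}
A finitely generated group $\Gamma$ is {\bf bifibered} if it has a finitely generated normal subgroup $N$ such that
\begin{enumerate}
\item $\Gamma/N$ is large; and
\item there is a homomorphism $\varphi$ from $\Gamma$ to a large group $A$ for which $\varphi(N)$ has finite index in $A$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:general}
Let $\Gamma$ be bifibered. There are a subgroup $\Gamma_0$ of finite index and a surjective homomorphism $\pi:\Gamma_0\to F\times F$ such that $\pi^{-1}(\D)$ is finitely generated. Moreover:
\begin{enumerate}
\item $\Gamma_0$ has a finitely generated subgroup with undecidable membership.
\item There is a computable sequence of finite subsets of $\Gamma_0$, each generating either $\Gamma_0$ or a subgroup of infinite index, such that no algorithm decides which alternative holds.
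\end{enumerate}
\end{theorem}

Proposition \ref{prop:dom} is a noncommutative relative of the openness of the Bieri--Neumann--Strebel invariant \cite{BNS}, by which a homomorphism to $\Z$ with finitely generated kernel keeps this property under small perturbations. The idea of perturbing a fibration by a second, independent homomorphism also appears, with abelian targets, in \cite{FV,KW}.

\subsection{Complex Hyperbolic Lattices}

Our examples of bifibered groups come from complex geometry.

\begin{theorem}\label{thm:examples}
\leavevmode
\begin{enumerate}
\item Let $\OO$ be $\Z[\ii]$, $\Z[\zeta_3]$ or $\Z[\zeta_5]$. There are a Hermitian form $h$ of signature $(2,1)$ and a bifibered group $\Lambda\subset\SL_3(\OO)$ that is a lattice in $\SU(h)$. For $\OO=\Z[\zeta_5]$, the lattice is cocompact.
\item If a compact connected K\"ahler manifold maps holomorphically onto a product of two curves of genus at least two, then its fundamental group is bifibered.
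\item Every large cocompact arithmetic lattice in $\PU(n,1)$, $n\geq2$, has a bifibered subgroup of finite index.
\end{enumerate}
\end{theorem}

All these groups therefore contain subgroups with undecidable membership. We record two further consequences for $3\times3$ matrices.

\begin{corollary}\label{cor:more}
\leavevmode
\begin{enumerate}
\item For each lattice $\Lambda$ in Theorem \ref{thm:examples} (1), no algorithm decides whether a given finite subset of $\Lambda$ generates a lattice in $\SU(h)$.
\item There are finitely many matrices in $\SU(3)$, with algebraic entries, that generate a group with undecidable membership.
\end{enumerate}
\end{corollary}

The lattices in Theorem \ref{thm:examples} (1) are those of Deligne and Mostow \cite{DM}, and their maps to triangle groups are known \cite{Der,Tol}. Kapovich \cite{Kap} used fibrations of complex hyperbolic surfaces over curves to prove incoherence. What is new here is Theorem \ref{thm:general} and its algorithmic consequences.

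\subsection{Organization}

Section \ref{sec:background} collects the results that we quote. We prove Proposition \ref{prop:dom} in Section \ref{sec:dom} and Theorem \ref{thm:general} in Section \ref{sec:general}. Section \ref{sec:examples} proves Theorem \ref{thm:examples} and deduces Theorem \ref{thm:main} and Corollary \ref{cor:more}. Section \ref{sec:discussion} describes what the method leaves open.

\section{Background}\label{sec:background}

\subsection{Subgroups of Direct Products}

For a finite set $R\subset F$, let $\ncl R$ be its normal closure, and let $\D_R$ be the subgroup of $F\times F$ generated by $\D$ and the elements $(e,r)$ with $r\in R$.

\begin{lemma}[Mihailova \cite{Mih}]\label{lem:mih}
One has $\D_R=\{(u,w):u^{-1}w\in\ncl R\}$. The index of $\D_R$ in $F\times F$ is the order of $F/\ncl R$.
\end{lemma}

\begin{proof}
The right-hand side is the preimage of the diagonal of $(F/\ncl R)^2$. It is thus a subgroup of the stated index, and it contains the generators of $\D_R$. Conversely,
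\[
(u,u)(e,r)(u,u)^{-1}=(e,uru^{-1}),
\]
so $\D_R$ contains $\{e\}\times\ncl R$. Finally, $(u,w)=(u,u)(e,u^{-1}w)$.
\end{proof}

We use the theorems of Novikov--Boone and Adian--Rabin in their two-generator forms; see \cite[Section 3]{Mil}.

\begin{theorem}\label{thm:classical}
\leavevmode
\begin{enumerate}
\item There is a finite set $R\subset F$ such that $\ncl R$ is not recursive.
\item There is a computable sequence of finite sets $R_m\subset F$ such that each group $F/\ncl{R_m}$ is trivial or infinite, and the set of $m$ for which it is trivial is not recursive.
\end{enumerate}
\end{theorem}

The next observation explains why Lemma \ref{lem:mih} cannot be applied directly.

\begin{proposition}\label{prop:noproduct}
If $\OO$ is the ring of integers of an imaginary quadratic field, then $\SL_3(\OO)$ does not contain $F\times\Z$.
\end{proposition}

\begin{proof}
Suppose that $z\in\SL_3(\OO)$ commutes with a nonabelian free subgroup. Its centralizer in $\GL_3(\C)$ is not solvable, so $z$ has two identical Jordan blocks. Hence $z$ is diagonalizable, with eigenvalues $\lambda,\lambda,\lambda^{-2}$. A repeated root of a cubic lies in the field of coefficients, so $\lambda$ is a unit of $\OO$. These units are roots of unity, and so $z$ has finite order.
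\end{proof}

\subsection{Deligne--Mostow Lattices}

Put $(z_1,z_2,z_3)=(0,1,\infty)$ and
\[
U=\PP^1\setminus\{z_1,z_2,z_3\},\qquad M=\{(z_4,z_5)\in U\times U:z_4\neq z_5\}.
\]
Let $\overline M$ be the blow-up of $\PP^1\times\PP^1$ at the three points $(z_l,z_l)$, $l\leq3$. The complement $\overline M\setminus M$ consists of ten curves $E_{ij}$, $1\leq i<j\leq5$. If $j\geq4$, then $E_{ij}$ is the proper transform of $\{z_i=z_j\}$. If $\{i,j,l\}=\{1,2,3\}$, then $E_{ij}$ is the exceptional curve over $(z_l,z_l)$. Let $T_{ij}\in\pi_1(M)$ be a meridian of $E_{ij}$.

\begin{theorem}[{Deligne--Mostow \cite[Sections 2 and 10--12]{DM}; see also \cite{Thu}}]\label{thm:DM}
Let $\mu_1,\dots,\mu_5\in(0,1)$ be rational numbers with sum $2$ and least common denominator $d$. Suppose that each
\[
k_{ij}=(1-\mu_i-\mu_j)^{-1}
\]
is a positive integer or $\infty$. Then there is a representation $\rho$ of $\pi_1(M)$ on $\Q(\zeta_d)^3$ that preserves a $\Z[\zeta_d]$-lattice and a Hermitian form $h$ of signature $(2,1)$, with the following properties.
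\begin{enumerate}
\item The image $\Gamma_\mu$ of $\rho$ in $\PU(h)$ is a lattice. It is cocompact if every $k_{ij}$ is finite.
\item The quotient of the complex ball by $\Gamma_\mu$ is the orbifold obtained from $\overline M$ by deleting the curves $E_{ij}$ with $k_{ij}=\infty$ and giving the others order $k_{ij}$. Thus the kernel of $\pi_1(M)\to\Gamma_\mu$ is the normal closure of the elements $T_{ij}^{k_{ij}}$ with $k_{ij}<\infty$.
\item If $s$ is prime to $d$ and the fractional parts of the numbers $s\mu_j$ have sum $1$, then the Galois conjugate of $h$ under $\zeta_d\mapsto\zeta_d^s$ is definite.
\end{enumerate}
\end{theorem}

\section{Proof of Proposition \ref{prop:dom}}\label{sec:dom}

The stabilizer is generated by the labels of loops in the Schreier graph of $X$. We show that every $S$-edge can be pushed down to height at most one. Moving the edge along $\sigma$ lowers it by two, at the cost of replacing its label by a word \eqref{eq:word}. By domination, this word climbs back by at most one.

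\begin{proof}[Proof of Proposition \ref{prop:dom}]
The action is transitive, so it suffices to treat the stabilizer $H$ of one point $x_0=(v_0,e)$. For each $v\in V$, choose $\theta_v\in\Gamma$ with $x_0\theta_v=(v,e)$, taking $\theta_{v_0}=e$. Set
\[
\theta(v,q)=\theta_v\,\sigma(q).
\]
Then $x_0\theta(x)=x$ and $\theta(x\sigma(u))=\theta(x)\sigma(u)$ for all $x\in X$ and $u\in F$. For $\gamma\in\Gamma$, define
\[
\beta(x,\gamma)=\theta(x)\,\gamma\,\theta(x\gamma)^{-1}\in H.
\]
It follows from the definitions that
\begin{equation}\label{eq:beta}
\beta(x,\gamma\delta)=\beta(x,\gamma)\,\beta(x\gamma,\delta),\qquad
\beta(x,\sigma(u))=e,\qquad
\beta(x_0,\eta)=\eta\quad(\eta\in H).
\end{equation}

Let $L\subset H$ be generated by the elements $\beta(x,s)$ with $|x|\leq1$ and $s\in S$. Since $V$ and $S$ are finite, $L$ is finitely generated. We claim that
\begin{equation}\label{eq:claim}
\beta(x,s)\in L\qquad\text{for all }x\in X\text{ and }s\in S.
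\end{equation}

We use induction on $|x|$. The case $|x|\leq1$ holds by definition. Let $x=(v,q)$ with $|q|\geq2$, and write $q=q'u$ with $|u|=2$ and $|q'|=|q|-2$. Put $y=(v,q')$, so that $x=y\sigma(u)$. By \eqref{eq:beta},
\[
\beta\big(y,\sigma(u)s\sigma(u)^{-1}\big)
=\beta(y,\sigma(u))\,\beta(x,s)\,\beta(xs,\sigma(u^{-1}))=\beta(x,s).
\]
Substituting the expression \eqref{eq:word} in the left-hand side gives
\[
\beta(x,s)=\beta(y,s_1)\,\beta(ys_1,s_2)\cdots\beta(ys_1\cdots s_{k-1},s_k).
\]
Each point $ys_1\cdots s_j$ has height at most $|y|+1=|x|-1$. Every factor thus lies in $L$ by induction, which proves \eqref{eq:claim}.

Now let $\eta\in H\cap N$. Writing $\eta$ as a word in $S$ and applying \eqref{eq:beta} and \eqref{eq:claim}, we find that $\eta=\beta(x_0,\eta)\in L$. Hence $H\cap N\subset L$. As $N$ is transitive, $HN=\Gamma$. The group $H/(H\cap N)\cong\Gamma/N$ is therefore finitely generated. Lifts of its generators, together with $L$, generate $H$.
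\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{sec:general}

\subsection{General Strategy of Proof}

We first pass to a subgroup of finite index that maps onto $F\times F$, with $N$ mapping onto the first factor. We then fix the words \eqref{eq:word}. There are finitely many of them, so their prefixes move a bounded distance in the first factor. Only after this do we replace the first factor by a much slower one, in which that distance shrinks to at most one. Proposition \ref{prop:dom} then applies.

A subgroup of finite index in a large group is large, because a subgroup of finite index in $F$ maps onto $F$. Consequently, a subgroup $\Gamma'$ of finite index in a bifibered group is bifibered, with normal subgroup $N\cap\Gamma'$.

\begin{lemma}\label{lem:reduction}
Every bifibered group has a subgroup $\Gamma_1$ of finite index, with a finitely generated normal subgroup $N_1\lhd\Gamma_1$ and a surjective homomorphism $p=(p_1,p_2):\Gamma_1\to F\times F$, such that $p(N_1)=F\times\{e\}$.
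\end{lemma}

\begin{proof}
Let $\Gamma,N,\varphi,A$ be as in Definition \ref{def:bif}. Choose a subgroup $A'\subset\varphi(N)$ of finite index and a surjection $\alpha:A'\to F$. Put $\Gamma'=\varphi^{-1}(A')$ and $N_1=N\cap\Gamma'$. Then $\Gamma'$ has finite index in $\Gamma$, the group $N_1$ is finitely generated, and $\varphi(N_1)=A'$.

The group $\Gamma'/N_1$ has finite index in $\Gamma/N$, so it is large. Hence there are a subgroup $\Gamma_1\subset\Gamma'$ of finite index that contains $N_1$, and a surjection $p_2:\Gamma_1\to F$ that is trivial on $N_1$. Let $p_1$ be the restriction of $\alpha\circ\varphi$ to $\Gamma_1$. Then $p(N_1)=F\times\{e\}$. Since $p_2$ is onto, so is $p$.
\end{proof}

\subsection{Slowing Down the First Factor}

\begin{lemma}\label{lem:slow}
For every integer $\ell\geq1$, there are a finite quotient $V=F/F_0$ and a map $c:V\times F\to F$ such that
\begin{enumerate}
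\item $c(v,gg')=c(v,g)\,c(vg,g')$ for all $v\in V$ and $g,g'\in F$;
\item $|c(v,g)|\leq1$ whenever $|g|\leq\ell$; and
\item the homomorphism $c(1,\cdot):F_0\to F$ is surjective, where $1$ is the identity of $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
By residual finiteness, choose $F_0$ to contain no nontrivial element of length at most $2\ell+6$. Consider the Cayley graph of $V$, with edges $v\to va$ and $v\to vb$. Let $\epsilon_a$ be the $a$-edge starting at $1$, and let $\epsilon_b$ be the $b$-edge starting at the image of $a^{\ell+3}$. These two starting points are at distance $\ell+3$. Thus each endpoint of $\epsilon_a$ is at distance greater than $\ell$ from each endpoint of $\epsilon_b$.

Give $\epsilon_a$ the weight $a$, give $\epsilon_b$ the weight $b$, and give every other edge the weight $e$. An edge crossed backwards has the inverse weight. Let $c(v,g)$ be the ordered product of the weights along the path that starts at $v$ and reads $g$. Backtracking does not change this product, and (1) follows.

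A reduced path of length at most $\ell$ visits no vertex twice, and it cannot meet both $\epsilon_a$ and $\epsilon_b$. It therefore crosses an edge of nontrivial weight at most once. This proves (2).

The edge $\epsilon_a$ lies on a cycle of $a$-edges, and $\epsilon_b$ lies on a cycle of $b$-edges. The graph thus remains connected when both edges are removed. So there is a closed path at $1$ that crosses $\epsilon_a$ once and avoids $\epsilon_b$, and another with the roles exchanged. Their weights generate $F$, which proves (3).
\end{proof}

\subsection{The Preimage of the Diagonal}

\begin{proof}[Proof of Theorem \ref{thm:general}]
By Lemma \ref{lem:reduction}, we may assume that there is a surjection $p=(p_1,p_2):\Gamma\to F\times F$ with $p(N)=F\times\{e\}$. Since $F$ is free, there is a homomorphism $\sigma:F\to\Gamma$ with $p(\sigma(u))=(e,u)$.

Let $S=S^{-1}$ be a finite generating set of $N$. For each $s\in S$ and each $u\in F$ of length two, fix an expression \eqref{eq:word}. This is possible because $N$ is normal. Choose $\ell\geq1$ such that
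\[
|p_1(s_1\cdots s_j)|\leq\ell
\]
for every prefix of each of these finitely many expressions. Let $V$, $F_0$ and $c$ be given by Lemma \ref{lem:slow}.

We let the first factor act on the left of $F$, through $c$, and the second factor on the right. That is, on $X=V\times F$ we set
\begin{equation}\label{eq:action}
(v,q)\,\gamma=\big(v\,p_1(\gamma),\ c(v,p_1(\gamma))^{-1}\,q\,p_2(\gamma)\big).
\end{equation}
By Lemma \ref{lem:slow} (1), this is a right action of $\Gamma$, and $(v,q)\sigma(u)=(v,qu)$.

Since $p_1(N)=F$, the group $N$ is transitive on $V$. By Lemma \ref{lem:slow} (3), the subgroup $N\cap p_1^{-1}(F_0)$ is transitive on $\{1\}\times F$. So $N$ is transitive on $X$. As $p_2(N)=\{e\}$, Lemma \ref{lem:slow} (2) gives
\[
|(v,q)s_1\cdots s_j|=\big|c(v,p_1(s_1\cdots s_j))^{-1}q\big|\leq|q|+1
\]
for each of the chosen prefixes. Thus $\sigma$ dominates $N$. By Proposition \ref{prop:dom}, the stabilizer $H$ of $(1,e)$ is finitely generated.

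Define
\[
\Gamma_0=p_1^{-1}(F_0),\qquad \pi(\gamma)=\big(c(1,p_1(\gamma)),\,p_2(\gamma)\big)\quad(\gamma\in\Gamma_0).
\]
The subgroup $\Gamma_0$ has finite index and contains $\sigma(F)$. The homomorphism $\pi$ is onto, since $\pi(N\cap\Gamma_0)=F\times\{e\}$ and $\pi(\sigma(u))=(e,u)$. By \eqref{eq:action}, we have $H=\pi^{-1}(\D)$. This proves the first assertion.

For a finite set $R\subset F$, let $H_R$ be generated by $H$ and $\sigma(R)$. It contains $\ker\pi$ and maps onto $\D_R$, so $H_R=\pi^{-1}(\D_R)$. Lemma \ref{lem:mih} gives
\[
\sigma(w)\in H_R\iff w\in\ncl R,\qquad\text{and}\qquad[\Gamma_0:H_R]=|F/\ncl R|.
\]
Fix words representing $\sigma(a)$, $\sigma(b)$ and a finite generating set of $H$. Then $\sigma(w)$ is computable from $w$, and a finite generating set of $H_R$ is computable from $R$. Claims (1) and (2) now follow from the corresponding parts of Theorem \ref{thm:classical}.
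\end{proof}

\section{Proofs of Theorems \ref{thm:examples} and \ref{thm:main}}\label{sec:examples}

\subsection{Theorem \ref{thm:examples} Claim (1)}

We apply Theorem \ref{thm:DM} to the three systems of weights in Table \ref{table}. In each of them $\mu_4=\mu_5$, and we write $m_l=k_{l4}=k_{l5}$ for $l=1,2,3$.

\begin{table}[ht]
\caption{Three Deligne--Mostow lattices}\label{table}
$\begin{array}{|c|c|c|c|c|}
\hline
(\mu_1,\dots,\mu_5)&\OO=\Z[\zeta_d]&(m_1,m_2,m_3)&(k_{23},k_{13},k_{12})&k_{45}\\
\hline\hline
(2,2,2,1,1)/4&\Z[\ii]&(4,4,4)&(\infty,\infty,\infty)&2\\
(3,3,2,2,2)/6&\Z[\zeta_3]&(6,6,3)&(6,6,\infty)&3\\
(2,2,2,2,2)/5&\Z[\zeta_5]&(5,5,5)&(5,5,5)&5\\
\hline
\end{array}$
\end{table}

\begin{proof}[Proof of Theorem \ref{thm:examples} Claim (1)]
The three rings are principal ideal domains. We may therefore regard $G=\rho(\pi_1(M))$ as a subgroup of $\GL_3(\OO)$.

Let $\gamma_1,\gamma_2,\gamma_3\in\pi_1(U)$ be the standard loops around $z_1,z_2,z_3$, and consider the quotient
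\[
\Delta=\langle\gamma_1,\gamma_2,\gamma_3\mid\gamma_1\gamma_2\gamma_3=\gamma_1^{m_1}=\gamma_2^{m_2}=\gamma_3^{m_3}=e\rangle
\]
of $\pi_1(U)$. In each row, $\sum_l1/m_l<1$. So $\Delta$ is a hyperbolic triangle group. It contains a closed surface group of genus at least two with finite index, and hence it is large.

The two coordinate projections $M\to U$ induce a homomorphism $\pi_1(M)\to\Delta\times\Delta$. Up to conjugacy, it acts on the meridians by
\[
T_{l4}\mapsto(\gamma_l,e),\qquad T_{l5}\mapsto(e,\gamma_l),\qquad T_{45}\mapsto(e,e),\qquad T_{ij}\mapsto(\gamma_l,\gamma_l),
\]
where $\{i,j,l\}=\{1,2,3\}$ in the last formula. Indeed, on a small loop around the exceptional curve over $(z_l,z_l)$, both coordinates turn once around $z_l$. The table shows that $m_l$ divides $k_{ij}$ whenever the latter is finite. Hence all the elements $T_{ij}^{k_{ij}}$ in Theorem \ref{thm:DM} (2) map to the identity. We obtain a homomorphism
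\[
(\varphi,\psi):G\longrightarrow\Gamma_\mu\longrightarrow\Delta\times\Delta.
\]

The projection $(z_4,z_5)\mapsto z_5$ is a fiber bundle $M\to U$ with connected fiber $U\setminus\{z_5\}$. Let $N\subset G$ be the image of the fundamental group of a fiber. It is finitely generated and normal. The map $\psi$ is onto and trivial on $N$, so $G/N$ is large. The inclusion $U\setminus\{z_5\}\subset U$ is surjective on fundamental groups, so $\varphi(N)=\Delta$. Thus $G$ is bifibered.

Since $G$ preserves $h$, the determinant of each of its elements is an algebraic integer all of whose conjugates have modulus one. It is therefore a root of unity in $\OO$. It follows that $\Lambda=G\cap\SL_3(\OO)$ has finite index in $G$, and so $\Lambda$ is bifibered. Its image in $\PU(h)$ has finite index in $\Gamma_\mu$, and the map $\SU(h)\to\PU(h)$ is a finite covering. Hence $\Lambda$ is a lattice in $\SU(h)$. In the third row all $k_{ij}$ are finite, so that lattice is cocompact.
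\end{proof}

\begin{remark}
If the kernel $K$ of $\Gamma_\mu\to\Delta\times\Delta$ were finitely generated, one could simply pull back a Mihailova subgroup. This fails already in the first row. Let $\Delta$ act on the unit disc. The cover of $M$ with deck group $\Delta\times\Delta$ consists of the pairs $(z,w)$ in the bidisc such that neither coordinate is an elliptic fixed point and $z\neq\delta w$ for all $\delta\in\Delta$.

For each $\delta$, the winding number of $z-\delta w$ is even on every lift of a relator in Theorem \ref{thm:DM} (2), because $k_{45}=2$. It thus defines a homomorphism $K\to\Z/2\Z$. Small loops around the graphs $z=\delta w$ show that these homomorphisms are pairwise distinct. So $K$ is not finitely generated.
\end{remark}

\subsection{Consequences for Matrices}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorems \ref{thm:examples} (1) and \ref{thm:general} (1), the group $\Lambda\subset\SL_3(\OO)$ has a finitely generated subgroup $H$ for which membership of words in the generators of $\Lambda$ is undecidable. A word can be multiplied out to a matrix. So membership in $H$ is also undecidable for matrices. The same subgroup serves in $\SL_n(\OO)$ for every $n\geq3$.

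The case $n=1$ is trivial. The group $\SL_2(\OO)$ has a subgroup of finite index that is the fundamental group of a hyperbolic $3$-manifold of finite volume. The membership problem is decidable in fundamental groups of compact $3$-manifolds \cite{FW}. Decidability passes to finite extensions by computing Schreier generators, and a matrix can be converted to a word by enumeration.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:more}]
A subgroup of a lattice is a lattice exactly when it has finite index. Claim (1) therefore follows from Theorem \ref{thm:general} (2).

For (2), take the third row of Table \ref{table} and $s=3$. The fractional parts of the numbers $s\mu_j$ all equal $1/5$. By Theorem \ref{thm:DM} (3), a Galois conjugate of $\Lambda$ preserves a definite Hermitian form with algebraic coefficients. A change of basis with algebraic entries carries it into $\SU(3)$. Both operations are computable and injective, so they preserve undecidability of membership.
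\end{proof}

\subsection{Theorem \ref{thm:examples} Claims (2) and (3)}

Let $f$ be a nonconstant holomorphic map from a compact connected complex manifold $Y$ to a compact curve $C$. Then $f_*\pi_1(Y)$ has finite index in $\pi_1(C)$. Indeed, $f$ lifts to the connected cover of $C$ corresponding to this subgroup. The image of the lift is both open and compact, so the cover is finite.

\begin{proof}[Proof of Theorem \ref{thm:examples} Claim (2)]
Let $(f_1,f_2):Z\to C_1\times C_2$ be the given surjection, and let $g:Z\to B$ be the map with connected fibers in the Stein factorization of $f_2$. After removing finitely many fibers, $g$ is a smooth fiber bundle $Z^\circ\to B^\circ$. The map $\pi_1(Z^\circ)\to\pi_1(Z)$ is onto. So the image $N$ in $\pi_1(Z)$ of the fundamental group of a fiber $Y\subset Z^\circ$ is finitely generated and normal.

The map $(f_1,f_2)$ has rank two on a dense open set. We may thus choose $Y$ such that $f_1|_Y$ is nonconstant. Then $f_{1*}(N)$ has finite index in the large group $\pi_1(C_1)$. Moreover, $f_{2*}$ is trivial on $N$, and its image has finite index in $\pi_1(C_2)$. Hence $\pi_1(Z)/N$ is large.
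\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples} Claim (3)]
Passing to finite index, we may assume that the lattice $\Gamma$ is torsion-free and maps onto $F$. Let $\mathbb B$ be the complex $n$-ball, and put $Z=\Gamma\backslash\mathbb B$. The pullback of $H^1(F,\R)$ is a two-dimensional subspace of $H^1(Z,\R)$ on which the cup product vanishes. By Catanese's isotropic subspace theorem \cite{Cat}, a compact K\"ahler manifold with such a subspace has a nonconstant holomorphic map to a curve $C$ of genus at least two. Let $f:\mathbb B\to C$ be the resulting $\Gamma$-invariant map.

Choose $o\in\mathbb B$ with $df_o\neq0$. The stabilizer of $o$ in $\PU(n,1)$ is transitive on the complex hyperplanes of the tangent space. Since $n\geq2$, there is $g\in\PU(n,1)$ such that $(f,f\circ g)$ has rank two at $o$. This condition on $g$ is open, and the commensurator of an arithmetic lattice is dense. We may therefore take $g$ in the commensurator.

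Then $\Gamma'=\Gamma\cap g^{-1}\Gamma g$ has finite index in $\Gamma$, and $(f,f\circ g)$ descends to a holomorphic map $\Gamma'\backslash\mathbb B\to C\times C$. Its image is a closed analytic set with nonempty interior, so it is onto. By Claim (2), $\Gamma'$ is bifibered.
\end{proof}

\section{Discussion}\label{sec:discussion}

\subsection{The Missing Case}

We have not settled Problem \ref{prob:main} for $\OO=\Z$, nor its analogue for $\SL_3(\Q)$. Our lattices are Zariski dense in $\SU(2,1)$. They consequently contain elements with nonreal trace, and cannot be conjugated into $\SL_3(\R)$. By Theorem \ref{thm:general}, a positive answer to the following question would give undecidability in the remaining classical cases.

\begin{question}
Does $\SL_3(\Z)$, or at least $\SL_3(\Q)$, contain a bifibered group?
\end{question}

The other imaginary quadratic rings also remain open. Our argument needs a lattice that virtually maps onto a free group, and we obtained such lattices only from the Deligne--Mostow list.

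\subsection{Freeness}

Free generation has recently been shown to be undecidable for integer matrices of larger size \cite{Free}. One may ask whether the same holds in $\SL_3(\Z[\ii])$.

Such a result cannot be obtained by testing freeness in the quotient $F\times F$. By \cite[Propositions 1.5 and 1.6]{CGL}, a tuple in $F\times F$ is a free basis of the subgroup it generates exactly when one of its two coordinate tuples is, and this condition is decidable. A proof for freeness would therefore have to use the structure of $\ker\pi$. Our argument avoids that structure by placing the whole kernel inside the subgroup.

\end{document}
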